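\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Gr}{\mathcal G}
\newcommand{\Tr}{\mathcal T}
\newcommand{\Br}{\mathcal B}
\newcommand{\abs}[1]{\lvert #1\rvert}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\med}{med}

\begin{document}

\title{Snowflake exponents in hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $x^s$ is the Dehn function of a finitely presented subgroup
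of a hyperbolic group for a dense set of numbers $s\in[2,\infty)$,
including every rational number in this range. The construction also
gives a group that acts geometrically on a CAT(0) square complex, is not
hyperbolic, and does not contain $\Z^2$.
\end{abstract}

\maketitle

\section{Introduction}

A hyperbolic group has linear Dehn function, but its finitely presented
subgroups need not. The first non-hyperbolic example was found by Brady
\cite{Brady}, and the first with a finite classifying space by Italiano,
Martelli and Migliorini \cite{IMM}. These subgroups are kernels of
homomorphisms to $\Z$. Such kernels, when finitely presented, satisfy a
polynomial isoperimetric inequality \cite{GS}, and an explicit bound for
Brady's group is given in \cite{KLS}. Exact Dehn functions have been
harder to find. Martelli \cite{Martelli} recently constructed a
non-hyperbolic CAT(0) subgroup of a hyperbolic group, and its Dehn
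function is necessarily quadratic. We know of no earlier example shown to
have Dehn function $x^s$ with $s>2$. (Much more is known about
distortion; see \cite{DR}.)

Among all finitely presented groups, the exponents of Dehn functions are
dense in $[2,\infty)$ \cite{BB} and include all rational numbers in this
range \cite{BBFS}. Brady and Forester \cite{BF} proved that density
persists among subgroups of CAT(0) groups. We prove that both statements
hold among subgroups of hyperbolic groups.

\begin{thma}
Let $m\geq n\geq 3$ be odd integers. There is a hyperbolic group
containing a finitely presented subgroup whose Dehn function is
$x^{1+\log_n m}$. The subgroup acts geometrically on a contractible
$2$--complex, and the hyperbolic group acts geometrically on a
contractible $3$--complex.
\end{thma}

Taking $m$ and $n$ to be powers of $3$ gives every rational exponent
$s\geq2$. Since a subquadratic Dehn function is linear, the closure of
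the isoperimetric spectrum of subgroups of hyperbolic groups is
$\{1\}\cup[2,\infty)$. The dimension of the ambient group cannot be
lowered: in a hyperbolic group of rational cohomological dimension $2$,
all finitely presented subgroups are hyperbolic \cite{Gersten,AM}.

The first step of the construction has consequences of its own.

\begin{thmb}
There is a non-hyperbolic group $V$ that acts geometrically on a
\textup{CAT(0)} square complex $X$ and embeds in a hyperbolic group. In
particular, $X$ contains a flat plane but $V$ does not contain $\Z^2$.
\end{thmb}

Gromov's flat closing problem \cite[6.B$_3$]{Gromov} asks whether a
non-hyperbolic CAT(0) group must contain $\Z^2$. It was answered
negatively by Martelli's group, which acts on a $4$--dimensional space
with a flat cone metric. Theorem B shows that flat closing also fails for
cube complexes, the setting studied in \cite{SW}, and that it fails in
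dimension $2$. The group $V$ is biautomatic by \cite{NR}, so it gives a
negative answer to Gersten's question of whether biautomatic groups
without $\Z^2$ subgroups are hyperbolic \cite[(H8)]{BMS}.

Our groups have torsion, and we do not know whether they are virtually
torsion-free. The hyperbolic group in Theorem A depends on $m$ and $n$.

\setcounter{tocdepth}{1}
\tableofcontents

\subsection*{Comparison with earlier constructions}
The snowflake groups of \cite{BB,BBFS} are assembled from copies of
$\Z^2$, and those of \cite{BF} from products of free groups. Commuting
elements supply the flat regions that carry the area of a large diagram.
Inside a hyperbolic group these regions must be aperiodic.

We obtain them from a substitution. The idea of forcing aperiodicity by
local rules that make tiles gather into larger tiles is due to the theory
of tilings \cite{Robinson,Mozes}. Kari and Papasoglu \cite{KP} built a
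non-positively curved square complex from an aperiodic tile set. The
known difficulty with this approach is that a flat in a square complex
may use reflected copies of the tiles, so it need not be one of the
intended tilings. Here we construct the links so that \emph{every} large
flat rectangle comes from the substitution.

\subsection*{An overview of the construction}
The group $V$ is the fundamental group of a square of finite groups. It
has an injective endomorphism $\phi$, realized by an embedding
$f\colon X\to X$ that stretches each square over an $m\times n$ grid. We
call the translates of $f(X)$ the \emph{children} of $X$. The ambient
group $W$ is the ascending HNN extension of $V$ defined by $\phi$.

For $f$ to exist, all edges along a side of the grid must have the same
stabilizer. Thus certain elements of each edge group must normalize the
adjacent edge groups. If they centralized those groups, $V$ would contain
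$\Z^2$. We make them act through a finite group with no short alternating
relations. In Section \ref{sec:grids} we deduce that large rectangles lie
in children and that distinct children have small overlap. In Section
\ref{sec:hyp} these facts are used to prove that $W$ is hyperbolic. This
step is a two-dimensional counterpart of Kapovich's work on mapping tori
of graph immersions \cite{Kapovich}.

\subsection*{Twisting}
As in the embedding trick of \cite{BF}, the subgroup $S$ is obtained by
twisting one edge map of a graph of groups by a map that becomes a
conjugation in the ambient group. In our case the twisting map is $\phi$,
which is not surjective. The injectivity criterion used in \cite{BF} is
therefore replaced by a bounded cancellation argument in a tree.

\subsection*{Computing the Dehn function}
The complex for $S$ contains rectangles of width $m^k$ and height $n^k$.
Crossing a twisted edge space divides the width by $m$, and the next such
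edge space can be reached by a vertical path of length about $n^k$. Hence
the ends of a horizontal side are at distance $O(n^k)$. This gives loops
of length $O(n^k)$ and area at least $(mn)^k$. The passage from
distortion $x^\beta$ to area $x^{1+\beta}$ resembles that in
\cite{Bridson}. For the upper bound we show that a rectangle of height
$d$ running between two edge spaces has width $O(d^\beta)$, where
$\beta=\log_n m$.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Dehn functions}
An action is \emph{geometric} if it is proper and cocompact. If a group
acts geometrically on a simply connected combinatorial $2$--complex, then
it is finitely presented. Its Dehn function $\delta(x)$ is the greatest
number of $2$--cells needed to fill an edge loop of length at most $x$ by
a van Kampen diagram. As usual, two functions are identified if each is
dominated by the other, where $g$ dominates $h$ if
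$h(x)\leq Cg(Cx+C)+Cx+C$ for some $C$. See \cite{BH} for this material,
and for CAT(0) spaces and complexes of groups.

\subsection*{Square complexes}
Let $X$ be a locally finite CAT(0) square complex whose edges are divided
into \emph{horizontal} and \emph{vertical} ones, alternating around each
square. A \emph{straight path} is a reduced edge path that is entirely
horizontal or entirely vertical. A \emph{horizontal tree} is a component
of the union of the horizontal edges. A \emph{row} is the carrier of a
hyperplane dual to vertical edges. The horizontal trees and the rows are
the vertices and edges of a dual tree.

A \emph{grid} is a combinatorial map $[0,p]\times[0,q]\to X$ that
preserves the two directions and takes adjacent squares to distinct
squares. It is a local isometry, hence an embedding with convex image. A
\emph{strip} is a grid of height or width $1$.

Distances in $X$ will be measured in the $\ell^1$ path metric, which is a
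median metric (see \cite{CDH}). Write $I(x,y)$ for the union of the
geodesics from $x$ to $y$, and $\med(x,y,z)$ for the median. A closed
convex set $C$ has a gate projection $\pi_C$. We use the following
standard facts.
\begin{itemize}
\item The map $\pi_C$ is $1$--Lipschitz and takes geodesics to
reparametrized geodesics. If $I(x,y)$ meets $C$, then
$I(x,y)\cap C=I(\pi_Cx,\pi_Cy)$.
\item Suppose four distinct points are cyclically ordered so that each
lies between its two neighbors. Then they are the corners of a
\emph{rectangle}, meaning a Euclidean rectangle with horizontal and
vertical sides contained in a grid.
\item If $I(x,y)$ misses $C$ and $\pi_Cx\neq\pi_Cy$, then these two
points are the ends of a side of a rectangle that meets $C$ only in that
side.
\item A hyperplane crossing two convex subcomplexes $C$ and $C'$ crosses
$\pi_C(C')$.
\end{itemize}

\subsection*{Finite quotients}
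Agol's theorem \cite{Agol}, together with \cite{HW}, shows that a
hyperbolic group acting geometrically on a CAT(0) cube complex is
residually finite. We need it in the following situation.

Let $A$ and $B$ be finite groups with a common subgroup $C$. Fix
$k\geq2$, and let $R$ be a finite set of words $a_1b_1\dotsm a_kb_k$ with
$a_i\in A$ and $b_i\in B$. Put
$\Gamma=(A*_CB)/\langle\!\langle R\rangle\!\rangle$. The \emph{coset
graph} of $\Gamma$ has vertex set $\Gamma/A\sqcup\Gamma/B$ and edge set
$\Gamma/C$. Let $F_A$ be the free group with one generator for each
occurrence of an $A$--letter in $R$, and define $F_B$ likewise.

\begin{lemma}\label{polygons}
Suppose that the natural maps $C*F_A\to A$ and $C*F_B\to B$ kill no
non-trivial element whose normal form has at most four occurrences of
free generators and their inverses. Then $\Gamma$ is residually finite,
and $A$ and $B$ embed in $\Gamma$ with intersection $C$. The coset graph
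has girth greater than $k/2$. If $k=2$, every embedded $4$--cycle in it
is a translate of a loop spelled by a word of $R$.
\end{lemma}

\begin{proof}
Attach to the edge of groups $A*_CB$ one $2k$--gon, with trivial group,
for each relator. The link in the local development at $A$ has vertex set
$A/C$. It has an edge from $gC$ to $gaC$ for each $g\in A$ and each
occurrence $a$ of an $A$--letter. By hypothesis its girth is at least
$5$, and the same holds at $B$. So the complex of groups is
non-positively curved when the polygons are regular and Euclidean, and it
is developable \cite[III.$\mathcal C$.4.17]{BH}. The development is a
CAT(0) complex with a geometric $\Gamma$--action, and its $1$--skeleton
is the coset graph. There are no $2$--cycles, so $A\cap B=C$. If $k=2$,
every $4$--cycle bounds a square.

Regular hyperbolic polygons with angles $2\pi/5$ give a CAT($-1$) metric,
so $\Gamma$ is hyperbolic. Cutting each polygon into $2k$ squares gives a
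CAT(0) square complex, so $\Gamma$ is residually finite. Finally, in the
Euclidean metric with unit edges, an embedded cycle of length $L$ is
null-homotopic in a ball of radius $L/2$. The null-homotopy covers a
whole polygon, and a polygon has diameter greater than $k/2$.
\end{proof}

\subsection*{A criterion for hyperbolicity}

\begin{proposition}[{\cite[Proposition 3.1]{Bowditch}}]\label{guess}
Let $\Gr$ be a connected graph and let $h\geq0$. Suppose that each pair
of vertices $p,q$ is assigned a connected subgraph $L(p,q)$ containing
them. Suppose that $L(p,q)$ has diameter at most $h$ when $d(p,q)\leq1$,
and that $L(p,q)$ always lies in the $h$--neighborhood of
$L(p,r)\cup L(r,q)$. Then $\Gr$ is hyperbolic.
\end{proposition}

\section{Group-theoretic constructions}\label{sec:groups}

Replacing $m$ and $n$ by their seventh powers does not change
$\beta=\log_nm$. We may therefore fix odd integers $m\geq n>1000$. The
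indices $\epsilon,\eta\in\{0,1\}$ are read modulo $2$.

\subsection*{The tile relations}
Divide $\Omega=[0,m]\times[0,n]$ into squares
$Q_{i,j}=[i-1,i]\times[j-1,j]$. Give the edge between $Q_{i,j}$ and
$Q_{i,j+1}$ a symbol $a_{i,j}$, and give the edge between $Q_{i,j}$ and
$Q_{i+1,j}$ a symbol $b_{i,j}$. These symbols and their inverses are the
\emph{letters}. To an interior vertex $(i,j)$ of $\Omega$ we associate
the relation
\begin{equation}\label{tile}
a_{i,j}\,b_{i,j+1}=b_{i,j}\,a_{i+1,j}.
\end{equation}
Its \emph{type} is $(i,j)$ modulo $2$. It has the form $ab'=ba'$, where
$a$ and $a'$ lie to the left and right of the vertex, and $b$ and $b'$
lie below and above it. Reflecting the picture replaces $(a,a',b,b')$ by
$(a',a,b^{-1},b'^{-1})$ or by $(a^{-1},a'^{-1},b',b)$, and gives an
equivalent relation. A \emph{tile relation} is any of the four reflected
forms of a relation \eqref{tile}.

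\subsection*{The group $Y$}
For each $k$, fix a finite group $E(k)$ with $k$ ordered generators that
satisfy no non-trivial reduced relation of length at most $4$.

For $\epsilon=0,1$, let $Y_\epsilon$ be a copy of $E((m-1)/2)$ whose
generators are the $y_i$ with $0<i<m$ and $i\equiv\epsilon$, in
increasing order. Apply Lemma \ref{polygons} to $Y_1*Y_0$ and the single
relator $y_1y_2\dotsm y_{m-1}$. By residual finiteness there is a finite
group $Y$, generated by $Y_0$ and $Y_1$, such that
\begin{equation}\label{product}
y_1y_2\dotsm y_{m-1}=1
\end{equation}
and such that the coset graph $\Lambda$, with vertices
$Y/Y_0\sqcup Y/Y_1$ and edges $Y$, has girth greater than $100$. Let
$o_\epsilon$ be the vertex $Y_\epsilon$ of $\Lambda$.

\subsection*{The edge groups $H_\eta$ and $K_\epsilon$}
Fix $\eta$ and consider the symbols $a_{i,j}$ with $j\equiv\eta$. Let
$E_0$ and $E_1$ be copies of $E((n-1)/2)$, generated by the $a_{1,j}$ and
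by the $a_{m,j}$ respectively, in increasing order of $j$. Let $M$ be the
free group on the remaining symbols. A symbol lies in $E_\epsilon$
exactly when the endpoint of its edge of type $(\epsilon,\eta)$ lies on
$\partial\Omega$. Every other symbol occurs exactly once in the relations
\eqref{tile} of type $(\epsilon,\eta)$.

Let $\widetilde H$ be the free product with one copy of $E_\epsilon$ for
each vertex $yo_\epsilon$ of $\Lambda$, and one copy of $M$ for each edge
of $\Lambda$. We identify $E_0$, $E_1$ and $M$ with the factors at $o_0$,
at $o_1$, and at the edge joining them. The group $Y$ acts on
$\widetilde H$ by permuting the factors, and $Y_\epsilon$ fixes
$E_\epsilon$ pointwise. Write the action as $y\cdot a$. Let
$\Sigma_\epsilon$ be the finite set consisting of $E_\epsilon-\{1\}$ and
all elements
\begin{equation}\label{special}
e\,(y\cdot\alpha)\,e'\qquad(e,e'\in E_\epsilon,\ \ y\in Y_\epsilon,\ \
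\alpha\text{ a letter in }M\text{ or }E_{\epsilon+1}).
\end{equation}

\begin{lemma}\label{edgegroup}
There is a finite $Y$--equivariant quotient $H^\circ$ of $\widetilde H$
in which the following hold, for each $\epsilon$.
\begin{enumerate}
\item The groups $E_0$ and $E_1$ embed and have trivial intersection.
Distinct letters remain distinct, and letters outside $E_\epsilon$ remain
outside it.
\item If the element \eqref{special} lies in $\Sigma_{\epsilon+1}$, then
$y=1$. If in addition $\alpha$ is a letter of $M$, then $e=e'=1$.
\item Let $a\in\Sigma_\epsilon-E_{\epsilon+1}$, let $1\leq k\leq20$, and
let $w_i\in Y_{\epsilon+i}-\{1\}$ for $1\leq i\leq k$. Then
$(w_k\dotsm w_1)\cdot a\notin\Sigma_{\epsilon+k+1}$.
\item Let $F$ be free on the symbols outside $E_\epsilon$. The map
$(E_\epsilon\times Y_\epsilon)*F\to H^\circ\rtimes Y_\epsilon$ kills no
non-trivial element involving at most four letters of $F$.
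\end{enumerate}
\end{lemma}

\begin{proof}
Each assertion says that finitely many specified elements are
non-trivial. The group $\widetilde H\rtimes Y$ is virtually free, hence
residually finite. So it suffices to verify the assertions in
$\widetilde H$, where (1) is clear.

The \emph{support} of an element of $\widetilde H$ is the set of cells of
$\Lambda$ whose factors occur in its normal form. An element of
$\Sigma_\epsilon$ has non-empty support in the closed star of
$o_\epsilon$, and its support contains at most one cell other than
$o_\epsilon$. The cell supporting $y\cdot\alpha$ lies in the closed star
of $o_{\epsilon+1}$ only if $y=1$. An element of $\Sigma_{\epsilon+1}$
whose support contains an edge cannot also have $o_\epsilon$ in its
support. This proves (2).

If (3) failed, the support of $a$ would lie in the closed stars of both
$o_\epsilon$ and $w_1^{-1}\dotsm w_k^{-1}o_{\epsilon+k+1}$. These
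vertices are at distance $k+1$ in $\Lambda$. The stars are disjoint if
$k\geq2$. If $k=1$ they meet only in $o_{\epsilon+1}$, which would give
$a\in E_{\epsilon+1}$.

For (4), note that $Y_\epsilon$ freely permutes its translates of the
factors $M$ and $E_{\epsilon+1}$. Hence the subgroup of
$\widetilde H\rtimes Y$ generated by $E_\epsilon$, $Y_\epsilon$, $M$ and
$E_{\epsilon+1}$ is $(E_\epsilon\times Y_\epsilon)*M*E_{\epsilon+1}$. Now
use the absence of short relations in $E_{\epsilon+1}$.
\end{proof}

Call this quotient $H_\eta^\circ$ and put
\[H_\eta=H_\eta^\circ\times\langle r_\eta\rangle,\]
where $r_\eta$ has order $2$ and is fixed by $Y$. The extra factor will
not be used until Section \ref{sec:embedding}.

Define $K_\epsilon$ in the same way as $H_\eta^\circ$, with the two
coordinates exchanged. It is built from the symbols $b_{i,j}$ with
$i\equiv\epsilon$. We write $E_\epsilon(H_\eta)$, $Y_\epsilon(H_\eta)$,
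$E_\eta(K_\epsilon)$ and $Y_\eta(K_\epsilon)$ for the groups occurring in
these four constructions. Matching the generators in order, we identify
\[Y_\epsilon(H_\eta)=E_\eta(K_\epsilon),\qquad
Y_\eta(K_\epsilon)=E_\epsilon(H_\eta).\]
For example, $b_{i,1}$ acts on $H_0$ as $y_i$, and $b_{i,n}$ acts on
$H_1$ as $y_i$.

\subsection*{The vertex groups $G_{\epsilon\eta}$}
Fix $\epsilon$ and $\eta$, and abbreviate $H=H_\eta$, $K=K_\epsilon$,
$E_\epsilon=E_\epsilon(H)$ and $Y_\epsilon=Y_\epsilon(H)$. The subgroup
$Y_\epsilon<K$ acts on $H$ fixing $E_\epsilon$, and the subgroup
$E_\epsilon<H$ acts on $K$ fixing $Y_\epsilon$. So the groups
\[A=H\rtimes Y_\epsilon,\qquad B=K\rtimes E_\epsilon\]
have the common subgroup $C=E_\epsilon\times Y_\epsilon$. Let
$\widehat G$ be the quotient of $A*_CB$ by the relations \eqref{tile} of
type $(\epsilon,\eta)$. Lemma \ref{polygons} applies, by Lemma
\ref{edgegroup}(4). In particular $H\cap K=E_\epsilon\cap Y_\epsilon=1$.
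There is a homomorphism $\kappa\colon\widehat G\to\Z/2$ that kills
$H_\eta^\circ$ and $K$ but not $r_\eta$.

Let $G_{\epsilon\eta}$ be a finite quotient of $\widehat G$ through which
$\kappa$ factors, and in which the finite set $AB\cup BA$ embeds.

\begin{lemma}\label{fourterm}
Suppose that $a,a'\in H$ and $b,b'\in K$ satisfy $ab'=ba'$ in
$G_{\epsilon\eta}$. Then at least one of the following holds.
\begin{enumerate}
\item[(i)] $a=a'\in E_\epsilon$.
\item[(ii)] $b=b'\in Y_\epsilon$ and $a'=b^{-1}\cdot a$.
\item[(iii)] There are a tile relation $a_*b_*'=b_*a_*'$ of type
$(\epsilon,\eta)$ and elements $e,e'\in E_\epsilon$ and
$y,y'\in Y_\epsilon$ such that
\[a=e\,(y\cdot a_*)\,e',\qquad a'=e\,(y'\cdot a_*')\,e'.\]
Moreover, if $e,e',y,y'$ are all trivial then
$(a,a',b,b')=(a_*,a_*',b_*,b_*')$.
\end{enumerate}
The same holds with the roles of $H$ and $K$ exchanged.
\end{lemma}

\begin{proof}
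The equation holds in $\widehat G$. The edges $C$, $aC$, $ab'C$, $bC$
form a loop in its coset graph, with vertices $A$, $aB$, $bA$, $B$. If
$aB=B$ then $a\in H\cap C=E_\epsilon$. In that case $(ab'a^{-1})a=ba'$
and $H\cap K=1$ give (i). Similarly, $bA=A$ gives (ii).

Otherwise the loop is embedded. By Lemma \ref{polygons} it is the
translate, by some $c\in C$, of the corresponding loop for a tile
relation. So there are $c_1,c_2,c_3\in C$ with $a=ca_*c_1$, $b=cb_*c_2$
and $ab'=ca_*b_*'c_3$. It follows that $b'=c_1^{-1}b_*'c_3$ and
$a'=c_2^{-1}a_*'c_3$. Now $a$ and $a'$ have trivial image in
$A/H=Y_\epsilon$, while $b$ and $b'$ have trivial image in
$B/K=E_\epsilon$. Hence we can write
\[c=ey,\qquad c_1=y^{-1}e',\qquad c_2=(ey')^{-1},\qquad c_3=y'^{-1}e'.\]
This gives (iii).
\end{proof}

\subsection*{The group $V$}
Let $Q$ be the unit square. Assign $G_{\epsilon\eta}$ to its corner
$(\epsilon,\eta)$. Assign $H_0$ and $H_1$ to its bottom and top sides,
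$K_0$ and $K_1$ to its left and right sides, and the trivial group to its
interior. Let $V$ be the fundamental group of this square of groups,
which is the direct limit of the diagram.

Because of the relations \eqref{tile}, there are well defined elements
$g_{i,j}\in V$, one for each square $Q_{i,j}$, such that
\[g_{1,1}=1,\qquad g_{i,j+1}=g_{i,j}a_{i,j},\qquad
g_{i+1,j}=g_{i,j}b_{i,j}.\]
Each $g_{i,1}$ normalizes $H_0$. By \eqref{product}, the element
$g_{m,1}=b_{1,1}\dotsm b_{m-1,1}$ centralizes $H_0$. The corresponding
statements hold along the other three sides of $\Omega$. Hence there is
an endomorphism $\phi\colon V\to V$ whose restrictions to $G_{00}$,
$G_{10}$, $G_{01}$ and $G_{11}$ are the conjugations $v\mapsto gvg^{-1}$
by $g=g_{1,1}$, $g_{m,1}$, $g_{1,n}$ and $g_{m,n}$ respectively.

\section{The CAT(0) structure}\label{sec:cat0}

\subsection*{The complex $X$}
Since $H_\eta\cap K_\epsilon=1$ in $G_{\epsilon\eta}$, each link of the
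square of groups is a bipartite graph without multiple edges. So the
square of groups is developable \cite[II.12.28]{BH}. Its development is a
locally finite CAT(0) square complex $X$ containing $Q$. The group $V$
acts geometrically on $X$, and simply transitively on its squares.
Vertices of $X$ have types $(\epsilon,\eta)$, and horizontal edges have
types $\eta$.

The squares $g_{i,j}Q$ form an $m\times n$ grid $D$. Its translates are
called \emph{supertiles}. The group $\phi(H_0)=H_0$ is the full
stabilizer of every edge in the bottom side of $D$, since it is
normalized by each $g_{i,1}$. The same holds for the other sides. Hence
the affine map $Q\to D$ extends to a map $f\colon X\to X$ satisfying
$f(vx)=\phi(v)f(x)$.

\begin{lemma}\label{embedding}
Subdivide each square of $X$ into $m\times n$ unit squares. Then $f$ is
an isometry from the subdivided complex onto a convex subcomplex of $X$.
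In particular $\phi$ is injective.
\end{lemma}

\begin{proof}
It suffices to check that $f$ embeds each vertex link as a full subgraph.
At an original vertex the map of links is an isomorphism, since $\phi$
restricts to a conjugation on the stabilizer. At a new vertex inside a
square, the link is a $4$--cycle and it embeds. At a new vertex inside a
horizontal edge, the link is complete bipartite, with two horizontal
vertices and $\abs{H_\eta}$ vertical ones. The horizontal ones have
distinct images because $D$ is a grid. The vertical ones have distinct
images because $H_\eta\cap K_\epsilon=1$. Vertical edges are similar.
Finally, a complete bipartite subgraph of a simple bipartite graph is
full. The last assertion follows because $V$ acts freely on squares.
\end{proof}

\subsection*{Children}
To each coset $g\phi(V)$ we associate the convex subcomplex $gf(X)$,
called a \emph{child} of $X$. It is tiled by the supertiles
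$g\phi(v)D$, which are said to \emph{belong} to it.

\begin{lemma}\label{supertiles}
\begin{enumerate}
\item If an edge lies in a side of a supertile belonging to a child $C$,
then every square containing that edge lies in $C$.
\item Two adjacent squares lie in $gD$ for at most one $g\in V$. In
particular, each supertile belongs to exactly one child.
\item Each compact subset of $X$ meets only finitely many children.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the stabilizer of the edge preserves $C$ and is transitive on the
squares containing the edge. For (2), let the squares be $vQ$ and $v'Q$.
If they lie in $gD$ then $v^{-1}v'$ is a letter. This letter determines
the positions of the two squares in $gD$, and hence determines $g$. For
(3), each square lies in exactly $mn$ supertiles.
\end{proof}

\section{Grids and children}\label{sec:grids}

In this section we show that all large grids in $X$ lie in children. The
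first two lemmas are stated in the horizontal direction, and they hold
equally in the vertical direction.

\subsection*{Labels}
Consider a grid in $X$. Label each interior edge by $v^{-1}v'$, where
$vQ$ is the square below it or to its left, and $v'Q$ is the square on
its other side. The label is a non-trivial element of an edge group. At
an interior vertex of type $(\epsilon,\eta)$ the four labels satisfy
$ab'=ba'$, so Lemma \ref{fourterm} applies. We speak of vertices of
\emph{kind} (i), (ii) or (iii) accordingly.

An interior vertex is \emph{good} if it is of kind (i) or (iii), and
\emph{bad} otherwise. At a good vertex both $a$ and $a'$ lie in
$\Sigma_\epsilon$. A bad vertex is of kind (ii) and has
$a\notin E_\epsilon$. A vertex is \emph{exact} if its relation is a tile
relation. The four squares at an exact vertex lie in a supertile.

\begin{lemma}\label{runs}
The interior vertices of a grid have the following properties.
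\begin{enumerate}
\item Vertically adjacent vertices are not both bad. Horizontally
adjacent vertices are not both of kind \textup{(i)}.
\item On a horizontal line, a non-empty run of bad vertices with a good
vertex at each end has more than $20$ vertices.
\item If three consecutive vertices on a horizontal line are good, then
the middle one is exact or of kind \textup{(i)}.
\item A horizontal line with $20$ consecutive good vertices contains a
path of length $9$ lying in a supertile.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) failed, the edge joining the two vertices would have its label in
the trivial group $E_0\cap E_1$ of $K_\epsilon$ or of $H_\eta$. Crossing
a bad vertex changes the horizontal label by the action of a non-trivial
element of the relevant $Y_\epsilon$. So (2) is Lemma \ref{edgegroup}(3).

In (3), suppose that the middle vertex has type $(\epsilon,\eta)$ and is
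of kind (iii). Its neighbors are good, so $a,a'\in\Sigma_{\epsilon+1}$.
At least one of $a_*$ and $a_*'$ is a letter of $M$. Lemma
\ref{edgegroup}(2) now shows that $y$, $y'$, $e$ and $e'$ are all
trivial. Hence the vertex is exact.

For (4), number the good vertices $1,\dotsc,20$. By (1) and (3), one of
the vertices $10$ and $11$ is exact. Its four squares lie in a supertile
$D'$. Walk from it along the line, toward the more distant vertical side
of $D'$. The next vertex is interior to $D'$, so the label of the edge
leading to it is a letter outside the group $E_\epsilon$ of that vertex.
Thus the vertex is not of kind (i), and it is exact by (3). Two of its
four squares are adjacent squares of $D'$, so all four lie in $D'$ by
Lemma \ref{supertiles}(2). We can continue as far as vertex $2$ or vertex
$19$, and this gives the required path.
\end{proof}

\begin{lemma}\label{strips}
Let $C$ be a child. If a strip has a horizontal side of length at least
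$9$ lying in $C$, then the strip lies in $C$. Consequently, a grid whose
sides have length at least $9$ lies in $C$ as soon as it has a straight
path of length $9$ in $C$.
\end{lemma}

\begin{proof}
By convexity, it suffices to show that one square of the strip lies in
$C$. Suppose that none does. By Lemma \ref{supertiles}(1), the given side
has no edge in the side of a supertile belonging to $C$. Among eight
consecutive inner vertices of the side, at most one lies on the boundary
of such a supertile. So four consecutive inner vertices are interior to
one supertile $D'$ belonging to $C$.

Form a $5\times2$ grid with these four interior vertices, using five
squares of the strip and five squares of $D'$. At each of the four
vertices, the vertical edge in $D'$ is labeled by a letter outside
$Y_\epsilon(H_\eta)=E_\eta(K_\epsilon)$. So none of them is of kind (ii),
and all are good. By Lemma \ref{runs}(1) and (3), one of the middle two
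is exact. Its four squares lie in $D'$ by Lemma \ref{supertiles}(2),
which is a contradiction.

For the last assertion, apply the first one repeatedly to strips parallel
to the given path, and then to strips in the other direction.
\end{proof}

\begin{proposition}\label{children}
Let $C$ and $C'$ be distinct children.
\begin{enumerate}
\item If $d(\pi_Cx,\pi_Cy)\geq10$, then $I(x,y)$ meets $C$.
\item The set $\pi_C(C')$ has diameter at most $64$.
\item Every rectangle whose sides have length at least $100$ lies in a
child.
\end{enumerate}
\end{proposition}

\begin{proof}
If (1) failed, some rectangle would meet $C$ exactly in a side of length
at least $10$. Since $C$ is a subcomplex, this side would run along
edges. Then Lemma \ref{strips} gives a contradiction.

For (2), we may assume by (1) that $P=C\cap C'$ is non-empty, and then
$\pi_C(C')=P$. Suppose that $P$ contains a straight path of length $17$.
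A subpath of length $9$ lies in a supertile $D'$ belonging to $C$, and
$D'\subset C'$ by Lemma \ref{strips}. Some pair of adjacent squares of
$D'$ lies in a single supertile belonging to $C'$. By Lemma
\ref{supertiles}(2), $D'$ belongs to both children, which is impossible.

Therefore $P$ meets each supertile of $C$, if at all, in a possibly
degenerate rectangle with sides of length at most $16$. Such a rectangle
meets two sides of the supertile only if it contains their common corner.
Now use the connectedness of $P$. If $P$ contains a corner of a
supertile, then it is the union of the rectangles containing that corner.
If it contains no corner but meets a side, then it is the union of the
rectangles containing its intersection with that side. Otherwise it is a
single rectangle. In each case its diameter is at most $64$.

For (3), enlarge the rectangle to a grid and take an interior horizontal
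line. By Lemma \ref{runs}(2), it has $20$ consecutive good vertices or
$20$ consecutive bad vertices. In the second case an adjacent interior
line has $20$ consecutive good vertices. Now apply Lemmas \ref{runs}(4)
and \ref{strips}.
\end{proof}

\section{Hyperbolicity of $W$}\label{sec:hyp}

Define
\[W=\langle\,V,t\mid tvt^{-1}=\phi(v)\text{ for all }v\in V\,\rangle.\]
This group acts geometrically on a contractible $3$--complex, namely the
tree of spaces made from copies of $X$ and mapping cylinders of $f$. We
prove that it is hyperbolic by guessing its geodesics. They will follow
geodesics of $X$, passing down into a child whenever they run through it
for a long time.

\subsection*{The graph $\Gr$}
Let $X_\infty$ be the direct limit of
$X\xrightarrow{f}X\xrightarrow{f}\dotsb$, and identify $X$ with its first
term. The group $W$ acts on $X_\infty$, with $t$ acting as $f$. For a
vertex $u=gV$ of the Bass--Serre tree put $X_u=gX$, and call
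$u^+=gt^{-1}V$ the \emph{parent} of $u$. The children of $u$ correspond
to the children of the complex $X_u$. Write $v\leq u$ if $u$ is $v$ or an
ancestor of $v$. Any two vertices have a common ancestor.

Let $d_u$ be the $\ell^1$ metric on $X_\infty$ in which $X_u$ has unit
squares. In this metric the squares of the $k$th ancestor of $u$ are
$m^{-k}\times n^{-k}$ rectangles. All these metrics have the same
geodesics and medians, and $nd_u\leq d_{u^+}\leq md_u$. Siblings define
the same metric. Let $\pi_u$ be the gate projection to $X_u$ and put
\[\rho_u(x,y)=d_u(\pi_ux,\pi_uy).\]
Then $\rho_{u^+}\geq n\rho_u$. Since $n>1000$, Proposition \ref{children}
gives the following.
\begin{enumerate}
\item[(H1)] If $\rho_u(x,y)\geq1/100$, then $I(x,y)$ meets $X_u$.
\item[(H2)] If $c,c'$ are distinct siblings and $x,y\in X_{c'}$, then
$\rho_c(x,y)\leq1/10$.
\item[(H3)] A rectangle in $X_u$ whose sides have $d_u$--length at least
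$100$ lies in $X_c$ for some child $c$ of $u$.
\end{enumerate}
For (H1), argue by downward induction from an ancestor whose complex
contains $x$ and $y$. Inductively $I(x,y)$ meets $X_{u^+}$, in the
interval $I(\pi_{u^+}x,\pi_{u^+}y)$, and Proposition \ref{children}(1)
applies to this interval.

Let $\Gr$ be the graph whose vertices are the pairs $(u,x)$ with
$x\in X_u$. Join $(u,x)$ to $(u^+,x)$, and join it to $(u,y)$ whenever
$d_u(x,y)\leq1$. The graph is connected and the action of $W$ on it is
cobounded. By Lemma \ref{supertiles}(3), a ball in $\Gr$ involves only
finitely many $u$, and only a bounded subset of each $X_u$. So the action
is metrically proper, and $W$ is quasi-isometric to $\Gr$.

\subsection*{The paths $L(p,q)$}
For a vertex $p=(v,x)$ of $\Gr$, write $p\leq u$ if $v\leq u$. Define
\[D_u(p,z)=\begin{cases}\infty&\text{if }p\leq u,\\
\rho_u(x,z)&\text{otherwise.}\end{cases}\]
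Given $p=(v,x)$ and $q=(w,y)$, choose a geodesic $\gamma$ from $x$ to $y$
in $X_\infty$. For $z\in\gamma$ put
\[\lambda_u(z)=\min\{D_u(p,z),D_u(q,z)\}.\]
Then $\lambda_{u^+}\geq n\lambda_u$. Each $\lambda_u$ is either
identically infinite or $1$--Lipschitz for $d_u$.

\begin{lemma}\label{levels}
If $z\in\gamma$ and $\lambda_c(z)\geq1/2$, then $z\in X_c$, and
$\lambda_{c'}(z)<1/2$ for every other sibling $c'$ of $c$.
\end{lemma}

\begin{proof}
Both $I(x,z)$ and $I(z,y)$ meet $X_c$, either at $x$ or $y$ or by (H1).
So $z$ lies between two points of $X_c$, and $z\in X_c$.

Suppose that $\lambda_{c'}(z)\geq1/2$ as well. If $p\leq c$, then
$x,z\in X_c$ and $\rho_{c'}(x,z)\geq1/2$, contrary to (H2). The case
$p\leq c'$ is symmetric. So $\rho_c(x,z)$ and $\rho_{c'}(x,z)$ are both
at least $1/2$. Take $z'\in\gamma$ between $x$ and $z$ with
$d_c(z',z)=1/4$. By (H1), $I(x,z')$ meets both $X_c$ and $X_{c'}$. Since
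$z$ lies in both, so does $z'$. This contradicts (H2).
\end{proof}

The set of $u$ with $\lambda_u(z)\geq1$ is non-empty, is closed under
taking parents, and contains no infinite descending chain. By the lemma
it is a ray. Let $u(z)$ be its least element. Note that $v\leq u(x)$ and
$w\leq u(y)$. Define
\begin{align*}
L_0(p,q)={}&\{(u(z),z)\mid z\in\gamma\}\\
&\cup\{(u,x)\mid v\leq u\leq u(x)\}\cup\{(u,y)\mid w\leq u\leq u(y)\},
\end{align*}
and let $L(p,q)$ be the subgraph spanned by the $1$--neighborhood of
$L_0(p,q)$.

This subgraph is connected. To see this, let $u=u(z_0)$, and let
$z\in\gamma$ satisfy $d_u(z,z_0)\leq1/2$. Then $\lambda_u(z)\geq1/2$, and
$\lambda_c(z)<2$ for each child $c$ of $u$. By Lemma \ref{levels},
$z\in X_u$, and $u(z)$ is $u^+$, $u$, or a child of $u$. So $(u(z),z)$ is
within distance $2$ of $(u,z_0)$, and connectedness follows from that of
$\gamma$.

If $p$ and $q$ are equal or adjacent, then $u(z)$ is the larger of $v$
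and $w$ for all $z\in\gamma$. In this case $L(p,q)$ has uniformly bounded
diameter.

\subsection*{Slim triangles}
Fix a vertex $o=(u,z)$ of $\Gr$, and write $\bar x$ for $\pi_ux$. For
$p=(v,x)$ and $q=(w,y)$ define
\[\langle p,q\rangle=\max\Bigl\{d_u\bigl(z,\med(z,\bar x,\bar y)\bigr),\
\sup_c\,\min\{D_c(p,z),D_c(q,z)\}\Bigr\},\]
where $c$ ranges over the children of $u$. Say that $u$ is
\emph{relevant} to $(p,q)$ if $p\leq u$, or $q\leq u$, or
$\rho_u(x,y)\geq1$.

\begin{lemma}\label{near}
If $u$ is relevant to $(p,q)$ and $\langle p,q\rangle\leq N$, then the
distance from $o$ to $L_0(p,q)$ is bounded in terms of $N$ and $m$.
\end{lemma}

\begin{proof}
Let $z_1=\med(z,\bar x,\bar y)$. Let $z_2$ be the point of the geodesic
$\pi_u\gamma$ that has the same $d_u$--distance from $\bar x$ as $z_1$.
The points
\[\med(\bar x,z_1,z_2),\quad z_1,\quad\med(\bar y,z_1,z_2),\quad z_2\]
coincide or are the corners of a rectangle with equal sides, of length
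$\ell$ say. If $\ell\geq100$, the rectangle lies in some child $X_c$ by
(H3). Then $\rho_c(x,z)$ and $\rho_c(y,z)$ are at least $\ell/m-N$, and
so $\ell\leq2mN$. Thus $d_u(z,z_2)$ is bounded.

Suppose that $\rho_u(x,y)\geq1$, or that both $p\leq u$ and $q\leq u$.
Then there is $z_3\in\gamma$ with $\rho_u(z_2,z_3)\leq1/2$ and
$\lambda_u(z_3)\geq1/2$. By Lemma \ref{levels}, $z_3\in X_u$, and either
$u(z_3)=u^+$ or $u(z_3)\leq u$. For each child $c$ of $u$ we have
$\lambda_c(z_3)\leq N+d_u(z,z_3)$. Each further descent divides this
bound by $n$. So $u(z_3)$ is a bounded distance from $u$ in the tree, and
$(u(z_3),z_3)$ is a bounded distance from $o$.

In the remaining case $\rho_u(x,y)<1$ and, say, $p\leq u$ and
$q\not\leq u$. Then $\lambda_u(x)<1$, so $(u,x)\in L_0(p,q)$. Also
$d_u(z,x)\leq N+1$.
\end{proof}

\begin{lemma}\label{slim}
Let $p_i=(v_i,x_i)$ for $i=1,2,3$, and suppose that $o\in L_0(p_1,p_2)$.
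Then for some $i\in\{1,2\}$, the vertex $u$ is relevant to $(p_i,p_3)$
and $\langle p_i,p_3\rangle\leq N$, where $N=102m$.
\end{lemma}

\begin{proof}
By the definition of $L_0$, we have $z\in I(\bar x_1,\bar x_2)$ and
$\langle p_1,p_2\rangle\leq1$. Moreover $p_1\leq u$, or $p_2\leq u$, or
$\rho_u(x_1,x_2)\geq2$.

Suppose that $u$ is not relevant to $(p_1,p_3)$. Then
$p_1,p_3\not\leq u$ and $\rho_u(x_1,x_3)<1$. It follows that $u$ is
relevant to $(p_2,p_3)$ and $\langle p_2,p_3\rangle\leq2$. So, by
symmetry, we may assume that $u$ is relevant to both pairs. Suppose, for
a contradiction, that $\langle p_i,p_3\rangle>N$ for $i=1,2$.

Put $z_i=\med(z,\bar x_i,\bar x_3)$. Since $z\in I(\bar x_1,\bar x_2)$,
the points $z$, $z_1$, $\med(\bar x_1,\bar x_2,\bar x_3)$, $z_2$ are the
corners of a possibly degenerate rectangle. If both $d_u(z,z_i)$ were at
least $100m$, this rectangle would lie in a child $X_c$. We would then
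have $\rho_c(z,x_i)\geq100$ for $i=1,2$, contrary to
$\langle p_1,p_2\rangle\leq1$. So we may assume that $d_u(z,z_1)<100m$.

Hence there is a child $c$ of $u$ such that $D_c(p_1,z)$ and $D_c(p_3,z)$
exceed $N$. Since $\langle p_1,p_2\rangle\leq1$, we have
\begin{equation}\label{ptwo}
D_c(p_2,z)=\rho_c(x_2,z)\leq1.
\end{equation}
Both $I(z,\bar x_1)$ and $I(z,\bar x_3)$ meet $X_c$, so both contain
$\pi_cz$. Therefore $d_u(z,\pi_cz)\leq d_u(z,z_1)<100m$. We claim that
\begin{equation}\label{claim}
z'\in I(z,\bar x_3)\ \text{ and }\ \rho_c(z,z')\leq2
\quad\Longrightarrow\quad d_u(z,z')\leq N.
\end{equation}
Indeed $D_c(p_3,z')\geq1$, so $I(z',\bar x_3)$ meets $X_c$ and contains
$\pi_cz'$. Thus $z'$ lies between $z$ and $\pi_cz'$, and
$d_u(z,\pi_cz')\leq100m+2m$.

By \eqref{ptwo}, we may apply \eqref{claim} to $z_2$. Since
$\langle p_2,p_3\rangle>N$, there is then a child $c'$ such that
$D_{c'}(p_2,z)$ and $D_{c'}(p_3,z)$ exceed $N$. It differs from $c$ by
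\eqref{ptwo}. The point $\pi_{c'}z$ lies in $I(z,\bar x_2)$, and the
point $z'=\pi_{c'}x_3$ lies in $I(z,\bar x_3)$. By \eqref{ptwo} and (H2),
\[\rho_c(z,z')\leq\rho_c(z,\pi_{c'}z)+\rho_c(\pi_{c'}z,z')\leq2.\]
If $p_3\leq c'$, then $z'=x_3$ and $p_3\not\leq c$, so
$D_c(p_3,z)\leq2$. Otherwise $D_{c'}(p_3,z)=\rho_{c'}(z',z)\leq N$ by
\eqref{claim}. Each alternative is a contradiction.
\end{proof}

\begin{theorem}\label{hyperbolic}
The group $W$ is hyperbolic.
\end{theorem}

\begin{proof}
By Lemmas \ref{near} and \ref{slim}, the subgraphs $L(p,q)$ satisfy the
hypotheses of Proposition \ref{guess}.
\end{proof}

\begin{proof}[Proof of Theorem B]
The complex $X$ contains the $m^k\times n^k$ grids $f^k(Q)$ for all $k$.
So $V$ is not hyperbolic, and $X$ contains a flat plane
\cite[III.H.1.5]{BH}. Since $\phi$ is injective, $V$ embeds in $W$.
\end{proof}

\section{The subgroup $S$}\label{sec:embedding}

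\subsection*{Colors}
The maps $\kappa$ on the vertex groups combine to give
$\kappa\colon V\to\Z/2$, and $\kappa\circ\phi=\kappa$. Color the square
$vQ$ \emph{black} if $\kappa(v)=0$ and \emph{white} otherwise. Rows and
supertiles are monochromatic, and $f$ preserves colors. Every horizontal
edge lies in squares of both colors.

Let $T_0$ and $T_1$ be the horizontal trees containing the bottom and top
of $Q$. Let $U_\eta$ be the stabilizer of $T_\eta$ in $\ker\kappa$. The
element $r_\eta$ preserves $T_\eta$, normalizes $U_\eta$, and exchanges
the colors. Also $f(T_0)\subset T_0$ and $\phi(U_0)\subset U_0$.

Let $X^\bullet$ be the component of the union of the black squares that
contains $Q$. It is a convex subcomplex containing $T_0$ and $T_1$. Its
stabilizer $V^\bullet$ acts simply transitively on its squares. Put
$X^\circ=r_1X^\bullet$ and $V^\circ=r_1V^\bullet r_1$. Then $X^\circ$ is
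white and meets $X^\bullet$ in $T_1$.

\subsection*{The group $S$ and the complex $Z$}
Define
\begin{equation}\label{Sdef}
S=\bigl\langle\,V^\bullet*_{U_1}V^\circ,\ s\ \big|\
s(r_1ur_1)s^{-1}=\phi(r_0ur_0)\text{ for all }u\in U_0\,\bigr\rangle.
\end{equation}
Without the twist $\phi$, these relations would be satisfied by
$s=r_0r_1$ in $V$. With the twist, there is a homomorphism
$\iota\colon S\to W$ that is the inclusion on $V^\bullet$ and $V^\circ$
and has
\[\iota(s)=t\,r_0r_1.\]

Let $Z$ be the corresponding tree of spaces, with the vertex spaces glued
directly to one another. Its \emph{blocks} are the translates
$gX^\bullet$ and $gX^\circ$ for $g\in S$. The blocks $X^\bullet$ and
$X^\circ$ are glued along $T_1$. For $x\in r_1T_0$, the point
$sx\in sX^\circ$ is glued to $f(r_0r_1x)\in T_0\subset X^\bullet$. All
other gluings are translates of these. Each type $0$ horizontal edge of a
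white block is thereby subdivided into $m$ edges.

The complex $Z$ is contractible, because it can be built by attaching one
block at a time along a tree. It is a union of rows meeting along
horizontal trees, and the dual graph $\Br$ is a tree. The inclusions of
$X^\bullet$ and $X^\circ$ in $X$ extend to an $\iota$--equivariant map
$\Phi\colon Z\to X_\infty$.

Let $\Tr$ be the tree dual to the rows of $X$. By Lemma \ref{embedding},
$f$ induces an embedding $\Tr\to\Tr$ that stretches each edge over $n$
edges. It follows that $U_0\cap\phi(V)=\phi(U_0)$. We can now describe
the blocks meeting each kind of horizontal tree of $Z$.
\begin{itemize}
\item The tree $T_1$ meets only $X^\bullet$ and $X^\circ$.
\item The tree $T_0$ meets $X^\bullet$ and the white blocks $usX^\circ$,
one for each coset $u\phi(U_0)$ in $U_0$. The map $\Phi$ embeds
$usX^\circ$ in the child $uf(X)$, with white image. Distinct cosets give
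distinct children.
\end{itemize}
By Lemma \ref{supertiles}(3), $Z$ is locally finite. The action of $S$ on
$Z$ is therefore geometric, and $S$ is finitely presented.

\begin{theorem}\label{injective}
The homomorphism $\iota\colon S\to W$ is injective.
\end{theorem}

\begin{proof}
Let $\Tr_\infty$ be the direct limit of the embeddings $\Tr\to\Tr$,
rescaled to be isometric. It is an $\mathbb R$--tree. The map $\Phi$
induces an equivariant map $\psi\colon\Br\to\Tr_\infty$ that embeds each
edge.

Distinct rows of $Z$ at $T_1$ map to distinct rows of $X$. So $\psi$ is
locally injective at vertices of type $1$. At $T_0$, the black rows map
to distinct black edges of $\Tr$, and each white row maps to a path of
$n$ white edges. Two white rows from one block give paths with no common
edge. Two white rows from different blocks lie in distinct children, so
their paths have at most $64<n$ common edges, by Proposition
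\ref{children}(2).

Consider a non-trivial geodesic in $\Br$ between vertices of type $1$.
Its image can backtrack only at vertices of type $0$. The backtracking
there never cancels the whole image of either adjacent edge. Removing it
leaves a non-trivial locally injective path in $\Tr_\infty$. Hence $\psi$
is injective on vertices of type $1$. So $\ker\iota$ stabilizes $T_1$.
The stabilizer of $T_1$ is $U_1$, on which $\iota$ is injective.
\end{proof}

\section{The Dehn function of $S$}\label{sec:dehn}

In this section we assume that $m>n$, so that $\beta=\log_nm>1$.

\subsection*{The lower bound}

\begin{proposition}\label{lower}
For each $k\geq1$ there is an edge loop in $Z$ of length at most $10n^k$
and area at least $(mn)^k$.
\end{proposition}

\begin{proof}
Let $D_k=f^k(Q)\subset X^\bullet$, and let $e_k\subset T_0$ be its bottom
side. The element $r_0=\phi(r_0)$ fixes $e_{k-1}$ pointwise. So the white
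grid $s(r_1D_{k-1})\subset sX^\circ$ has its type $0$ side glued exactly
onto $f(e_{k-1})=e_k$.

Its other horizontal side is the top side of an $S$--translate of
$D_{k-1}$. To see this, choose $g\in V^\bullet$ carrying a square in the
top row of $D_{k-1}$ to $Q$. All edges in the top side of $D_{k-1}$ have
the same stabilizer, so the top side of $gD_{k-1}$ lies in $T_1$ and is
fixed pointwise by $r_1$. Thus $gD_{k-1}\subset X^\bullet$ and
$r_1gD_{k-1}\subset X^\circ$ share this side. Now translate both grids by
$s(r_1g^{-1}r_1)\in S$.

We have joined $e_k$ to a translate of $e_{k-1}$ by a white grid followed
by a black grid, each of height $n^{k-1}$. Repeat this until a translate
of the single edge $e_0$ is reached. Let $P_k$ be the union of these
grids with $D_k$. Choose a non-trivial $h\in H_1^\circ$. The element
$\phi^k(h)\in V^\bullet$ fixes the top side of $D_k$ pointwise and moves
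the adjacent row. Glue $P_k$ to $\phi^k(h)P_k$ along this side.

The result is a disk whose rows form a geodesic in $\Br$, so its
$2$--cells are distinct. It has at least $(mn)^k$ of them. It has at most
$4n^k$ rows, and its boundary consists of two vertical edges for each row
together with two horizontal edges. Since $Z$ is contractible and
$2$--dimensional, the boundary bounds a unique cellular $2$--chain. So
every filling uses every cell of the disk.
\end{proof}

\subsection*{Rectangles between edge spaces}

\begin{lemma}\label{colorchange}
Suppose that a rectangle in $X$ changes color across two interior
horizontal lines at distance $d\geq1$. Then its width $w$ is at most
$100d^\beta$.
\end{lemma}

\begin{proof}
We use induction on the integer $d$. We may assume that the rectangle is
a grid and that $w\geq100$. The labels along the two lines lie outside
$H_\eta^\circ$, and hence outside $\Sigma_0\cup\Sigma_1$. So all interior
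vertices on these lines are bad. By Lemma \ref{runs}(1), there is an
interior line all of whose interior vertices are good. By Lemmas
\ref{runs}(4) and \ref{strips}, nine consecutive columns of the grid lie
in a child $C$.

Supertiles are monochromatic, so the two lines run along sides of
supertiles belonging to $C$. Hence $d$ is a multiple of $n$, and the
whole grid lies in $C$ by Lemma \ref{strips}. Translate $C$ to $f(X)$ and
apply $f^{-1}$. We obtain a rectangle of width $w/m$ that changes color
across two lines at distance $d/n$. By induction
$w/m\leq100(d/n)^\beta$, and $n^\beta=m$.
\end{proof}

In $Z$ we measure horizontal distance within a row by giving each of its
$2$--cells width $1$. The unit of width is constant on a block. It
changes by a factor of at most $m$ between blocks that meet.

\begin{lemma}\label{band}
Let $R_0,\dotsc,R_{d+1}$ be rows forming a geodesic in $\Br$, with
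$d\geq1$. Suppose that $R_1,\dotsc,R_d$ lie in one block, which contains
neither $R_0$ nor $R_{d+1}$. Then any two vertical arcs crossing all of
these rows are at distance at most $100d^\beta$ in $R_1$.
\end{lemma}

\begin{proof}
Consecutive rows meet in subtrees, so the two arcs bound a band of
vertical arcs. Let $w$ be its width in $R_1$. Translate the block to
$X^\bullet$ or to $sX^\circ$. Then $\Phi$ maps it, and every block
meeting it, into $X$, preserving colors.

If $R_0$ or $R_{d+1}$ has the same color as the block, then the block is
white and a cross-section of the band maps into two distinct children. In
this case $w\leq64$. Otherwise Lemma \ref{colorchange} applies to the
image of the band. It gives $w\leq100d^\beta$ for the block $X^\bullet$,
and $mw\leq100(nd)^\beta$ for the block $sX^\circ$. These inequalities
are the same.
\end{proof}

\subsection*{The upper bound}
Let $\Delta$ be a least-area van Kampen diagram over $Z$. Each $2$--cell
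has exactly two vertical edges, so the $2$--cells are partitioned into
\emph{corridors}, joined along vertical edges. Since $\Delta$ is reduced,
each corridor maps injectively into a row. In particular no corridor is
an annulus, and each has two end edges on $\partial\Delta$. For the same
reason, two corridors that share a horizontal edge map to different rows.
Write $\abs{c}$ for the number of cells in a corridor $c$.

\begin{proposition}\label{corridors}
There is a constant $N$, depending only on $m$ and $n$, with the
following property. If an arc of $\partial\Delta$ of length $\ell$ begins
and ends with the two end edges of a corridor $c$, then
$\abs{c}\leq N\ell^\beta$.
\end{proposition}

\begin{proof}
Since $\beta>1$, we can choose $N$ such that
\begin{equation}\label{constant}
m+(m^2N)^{1/\beta}(100m)^{1-1/\beta}\leq N.
\end{equation}
We use induction on $\ell$. Follow the vertical arcs that leave $c$ on
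the side of the given boundary arc, ignoring the finitely many that meet
a vertex. Each crosses a nested sequence of at most $\ell$ corridors and
ends on the boundary arc. The corresponding rows, beginning with that of
$c$, form a geodesic in $\Br$. A \emph{break} is a place where two
consecutive rows lie in different blocks. We measure a set of vertical
arcs by its width in $c$.

The arcs that reach the boundary after at most one break have total width
at most $m\ell$.

Let $c_1,\dotsc,c_k$ be the corridors that the other arcs enter at their
second break, and let $w_i$ be the width of the set of arcs entering
$c_i$. All arcs from $c$ to a given corridor cross the same sequence of
corridors. So no $c_i$ separates $c$ from another $c_j$. Thus the $c_i$
cut off disjoint boundary arcs, whose lengths $\ell_i$ satisfy
$\sum\ell_i<\ell$. The induction hypothesis and Lemma \ref{band} give,
respectively,
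\[w_i\leq m^2\abs{c_i}\leq m^2N\ell_i^\beta\qquad\text{and}\qquad
w_i\leq100m\,\ell^\beta.\]
Taking a weighted geometric mean, we obtain
\[w_i\leq(m^2N)^{1/\beta}(100m)^{1-1/\beta}\,\ell_i\,\ell^{\beta-1}.\]
Therefore $\abs{c}\leq m\ell+\sum w_i\leq N\ell^\beta$ by
\eqref{constant}.
\end{proof}

\begin{theorem}\label{dehn}
If $m>n$, the Dehn function of $S$ is $x^{1+\beta}$.
\end{theorem}

\begin{proof}
A least-area diagram with boundary length $L$ has at most $L/2$
corridors. By Proposition \ref{corridors} its area is at most
$NL^{1+\beta}$. On the other hand, Proposition \ref{lower} gives
$\delta(10n^k)\geq(n^k)^{1+\beta}$ for all $k\geq1$. Since $\delta$ is
non-decreasing, it dominates $x^{1+\beta}$.
\end{proof}

\begin{proof}[Proof of Theorem A]
The group $W$ is hyperbolic by Theorem \ref{hyperbolic}, and it acts
geometrically on a contractible $3$--complex. If $m=n$, take the subgroup
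$V$, acting on $X$. It is CAT(0) and not hyperbolic, so its Dehn function
is $x^2$. If $m>n$, take the subgroup $S$, acting on $Z$, and apply
Theorems \ref{injective} and \ref{dehn}.
\end{proof}

\begin{thebibliography}{BBFS09}

\bibitem[Ago13]{Agol}
I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by
I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013).

\bibitem[AM21]{AM}
S.~Arora and E.~Mart\'{\i}nez-Pedroza, \emph{Subgroups of word hyperbolic
groups in rational dimension 2}, Groups Geom. Dyn. \textbf{15} (2021).

\bibitem[BMS]{BMS}
G.~Baumslag, A.~G. Myasnikov and V.~Shpilrain, \emph{Open problems in
combinatorial group theory}, online list, section on hyperbolic and
automatic groups.

\bibitem[Bow14]{Bowditch}
B.~H. Bowditch, \emph{Uniform hyperbolicity of the curve graphs}, Pacific
J. Math. \textbf{269} (2014).

\bibitem[Bra99]{Brady}
N.~Brady, \emph{Branched coverings of cubical complexes and subgroups of
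hyperbolic groups}, J. London Math. Soc. (2) \textbf{60} (1999).

\bibitem[BB00]{BB}
N.~Brady and M.~R. Bridson, \emph{There is only one gap in the
isoperimetric spectrum}, Geom. Funct. Anal. \textbf{10} (2000).

\bibitem[BBFS09]{BBFS}
N.~Brady, M.~R. Bridson, M.~Forester and K.~Shankar, \emph{Snowflake
groups, Perron--Frobenius eigenvalues and isoperimetric spectra}, Geom.
Topol. \textbf{13} (2009).

\bibitem[BF17]{BF}
N.~Brady and M.~Forester, \emph{Snowflake geometry in CAT(0) groups}, J.
Topol. \textbf{10} (2017); arXiv:1602.08379.

\bibitem[Bri99]{Bridson}
M.~R. Bridson, \emph{Fractional isoperimetric inequalities and subgroup
distortion}, J. Amer. Math. Soc. \textbf{12} (1999).

\bibitem[BH99]{BH}
M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive
curvature}, Springer, 1999.

\bibitem[CDH10]{CDH}
I.~Chatterji, C.~Dru\c{t}u and F.~Haglund, \emph{Kazhdan and Haagerup
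properties from the median viewpoint}, Adv. Math. \textbf{225} (2010).

\bibitem[DR26]{DR}
P.~Dani and T.~Riley, \emph{The distortion of finitely generated
subgroups in hyperbolic groups}, arXiv:2611.26326.

\bibitem[Ger96]{Gersten}
S.~M. Gersten, \emph{Subgroups of word hyperbolic groups in dimension 2},
J. London Math. Soc. (2) \textbf{54} (1996).

\bibitem[GS02]{GS}
S.~M. Gersten and H.~Short, \emph{Some isoperimetric inequalities for
kernels of free extensions}, Geom. Dedicata \textbf{92} (2002).

\bibitem[Gro93]{Gromov}
M.~Gromov, \emph{Asymptotic invariants of infinite groups}, London Math.
Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.

\bibitem[HW08]{HW}
F.~Haglund and D.~T. Wise, \emph{Special cube complexes}, Geom. Funct.
Anal. \textbf{17} (2008).

\bibitem[IMM23]{IMM}
G.~Italiano, B.~Martelli and M.~Migliorini, \emph{Hyperbolic 5-manifolds
that fiber over $S^1$}, Invent. Math. \textbf{231} (2023).

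\bibitem[Kap00]{Kapovich}
I.~Kapovich, \emph{Mapping tori of endomorphisms of free groups}, Comm.
Algebra \textbf{28} (2000).

\bibitem[KP99]{KP}
J.~Kari and P.~Papasoglu, \emph{Deterministic aperiodic tile sets}, Geom.
Funct. Anal. \textbf{9} (1999).

\bibitem[KLS25]{KLS}
R.~Kropholler, C.~Llosa Isenrich and I.~Soroko, \emph{Explicit polynomial
bounds on Dehn functions of subgroups of hyperbolic groups}, preprint,
2025.

\bibitem[Mar25]{Martelli}
B.~Martelli, \emph{A 4-dimensional pseudo-Anosov homeomorphism},
arXiv:2511.10530.

\bibitem[Moz89]{Mozes}
S.~Mozes, \emph{Tilings, substitution systems and dynamical systems
generated by them}, J. Analyse Math. \textbf{53} (1989).

\bibitem[NR98]{NR}
G.~A. Niblo and L.~D. Reeves, \emph{The geometry of cube complexes and
the complexity of their fundamental groups}, Topology \textbf{37} (1998).

\bibitem[Rob71]{Robinson}
R.~M. Robinson, \emph{Undecidability and nonperiodicity for tilings of
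the plane}, Invent. Math. \textbf{12} (1971).

\bibitem[SW11]{SW}
M.~Sageev and D.~T. Wise, \emph{Periodic flats in CAT(0) cube complexes},
Algebr. Geom. Topol. \textbf{11} (2011).

\end{thebibliography}

\end{document}
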